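\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mr}{\mathfrak{r}}
\newcommand{\mR}{\mathfrak{R}}
\newcommand{\mB}{\mathfrak{B}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Risk}{\mathrm{Risk}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\title{On Polynomial-Time Near-Minimax Estimation over Polytopes\\ in Mixture and Poisson Inverse Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A signal from a polytope with $n$ given vertices is observed through $N$ independent draws from a distribution that depends linearly on it. Equivalently, the data come from a mixture of $n$ known densities. We construct a polynomial-time estimate whose squared Hellinger risk is within a factor $O(\ln^4(nN))$ of the minimax risk for {\em every} such problem, with no assumption on the densities. The estimate needs no tuning, tolerates misspecification, and is also locally near-minimax. The result extends to continuous mixtures and to Poisson observations with an arbitrary nonnegative sensing matrix. Maximum likelihood does not have this property. Although the minimax risk can be nearly attained in polynomial time, we show that its value is NP-hard to approximate within a factor $n^{1/2-c}$, for any $c>0$.
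\end{abstract}

\section{Introduction}
We study signal recovery from indirect data of the following kind. The signal $x$ lies in the standard simplex $X\subset\bR^n$, probability densities $a_1,\dots,a_n$ are given, and we observe
\begin{equation}\label{model}
\omega_1,\dots,\omega_N\ \hbox{ independent, with density }\ p_x=Ax:=\sum_jx_ja_j .
\end{equation}
On a finite sample space $A$ is a stochastic matrix, and the vector of empirical frequencies equals $Ax$ plus a noise whose law depends on $x$. Thus (\ref{model}) is a linear inverse problem. Any polytope given by its vertices reduces to the simplex by taking the weights of the vertices as the signal.

The operational approach to inverse problems \cite{JNbook} asks for one efficient routine which, on general problem data, does nearly as well as the best estimate for those data. Polyhedral estimates achieve this when the noise is Gaussian and the signal set is an ellitope \cite{JN20}. Juditsky and Nemirovski \cite{JN22} extended their design to polytopes intersected with ellitopes and to signal-dependent noise, taking the recovery of mixture proportions as their motivating example. That extension comes without an optimality guarantee. For Gaussian noise, L.~Zhang \cite{Zhang} found an efficient estimate of $Ax$ that is near-minimax over the $\ell_1$-ball for every $A$, and he approximated the minimax risk efficiently as well; see \cite{Neykov} for recent results on symmetric norm balls. Zhang's theorem is the closest predecessor of ours. It relies on one Euclidean metric that serves all signals, whereas in (\ref{model}) the local metric changes with $x$ by unbounded factors.

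Work on (\ref{model}) itself is of three kinds. Entropy methods give near-optimal estimates in great generality, but they search over nets of exponential size \cite{Birge,YB,BBS}. Aggregation theory treats the worst dictionary $a_1,\dots,a_n$ of a given size, or imposes conditions such as bounded density ratios \cite{LB,DS}; the sharp worst-case rate $n/N$ was obtained recently in \cite{CLMQZ}. Finally, efficient estimates are known to be optimal or nearly so for particular models. Examples are maximum likelihood for Gaussian and exponential family mixtures \cite{HM,WL,YZ}, and $\ell_1$-methods for Poisson data under restricted eigenvalue conditions \cite{LR}. We know of no earlier efficient estimate that is near-minimax for each dictionary.

Our main result is such an estimate. Writing $h$ for the Hellinger distance, we prove that for all $n$, $N$ and $a_1,\dots,a_n$,
\begin{equation}\label{intro}
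\sup_{x\in X}\bE\,h^2(\wh p,p_x)\ \le\ C\ln^4(nN)\ \inf_{\wt p}\,\sup_{x\in X}\bE\,h^2(\wt p,p_x).
\end{equation}
Here $C$ is an absolute constant, and $\wh p$ is obtained by solving polylogarithmically many convex programs. In each program the contribution of every component to the likelihood ratio is clipped, and the clipping levels are optimized under a common budget. We also identify the minimax risk, up to the same factor, through the spectrum of the Fisher information. This quantity turns out to be NP-hard to approximate. So, unless P$=$NP, the method of \cite{JN20,JN22,Zhang}, which is to minimize a computable risk bound and prove that the bound is nearly tight, cannot yield (\ref{intro}).

The loss in (\ref{intro}) is measured on $Ax$. For a general linear image $Bx$ in a general norm we get near-optimality only when the minimax Hellinger risk is nearly parametric (Corollary \ref{cor}). We do not settle the remaining cases of that problem, and we do not treat intersections with ellitopes.

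Section \ref{sec:setting} fixes the setting and gives the lower bound. Section \ref{sec:design} builds the estimate and states the main theorems. Section \ref{sec:ill} contains two illustrations. Proofs are collected in the appendix.

\section{Setting and goal}\label{sec:setting}
\subsection{The problem}
The $a_j$ are densities with respect to a common measure on an arbitrary measurable space, and $n,N\ge2$. We put $\cP=\{p_x:x\in X\}$, $\bar p=\frac1n\sum_ja_j$, and
\[
L=2+\ln(nN).
\]
Throughout, $0/0=0$, and $C$ denotes absolute constants whose values may change. For nonnegative integrable functions let $h^2(p,q)=\int(\sqrt p-\sqrt q)^2$. The risk of an estimate and the minimax risk are
\[
\Risk[\wt p\,|\,p]=\bE_p\,h^2(\wt p,p),\qquad \Risk^*=\inf_{\wt p}\sup_{p\in\cP}\Risk[\wt p\,|\,p].
\]
Our estimate will access the problem only through the numbers $a_j(\omega_i)$. Running time is counted in arithmetic operations.

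\subsection{Applications: continuous mixtures and Poisson counts}\label{sec:appl}
Two other models reduce to (\ref{model}).

In a {\em continuous mixture} the data have density $\int a_\theta\,\nu(d\theta)$, where $\{a_\theta:\theta\in\Theta\}$ is a known family and $\nu$ is an arbitrary probability measure. We take as dictionary a {\em net}: members $a_1,\dots,a_n$ of the family such that $\min_jh^2(a_\theta,a_j)\le1/N$ for all $\theta$. If $\Theta$ is a bounded set of fixed dimension and $\theta\mapsto a_\theta$ is H\"older continuous in $h$, then $n$ is polynomial in $N$.

In a {\em Poisson inverse problem} we observe independent Poisson counts with mean vector $\lambda=Ax\in\bR^d_+$, where $x$ is in the convex hull of given points $v_1,\dots,v_n$ and $Av_j\ge0$. The loss is $h^2(\wh\lambda,\lambda)=\sum_i(\wh\lambda_i^{1/2}-\lambda_i^{1/2})^2$. We write $\bar\lambda=\max[2,\max_j\|Av_j\|_1]$.

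\subsection{Minimax risk: preliminaries}
For $x\in X$ define the positive semidefinite matrices
\[
G(x)=\Big[\int\frac{x_ia_i\,x_ja_j}{p_x}\Big]_{i,j},\qquad
F(x)=G(x)-xx^T=\Big[\int\frac{x_i(a_i-p_x)\,x_j(a_j-p_x)}{p_x}\Big]_{i,j}.
\]
The matrix $F(x)$ is the Fisher information for relative changes of the weights. With $\lambda_i(\cdot)$ denoting eigenvalues, put
\[
\mr(x)=\sum_i\min\big[\lambda_i(F(x)),1/N\big],\qquad \mR=\sup_{x\in X}\mr(x).
\]
Sums of this form are familiar from kernel regression \cite{Mendelson}.

\begin{proposition}\label{prop:lower}
For every $x\in X$ there is a prior distribution of $q\in\cP$ such that $\bE_q\,h^2(q,p_x)\le\mr(x)$ and $\bE_q\,\Risk[\wt p\,|\,q]\ge\mr(x)/1000$ for every estimate $\wt p$. In particular, $\Risk^*\ge\mR/1000$.
\end{proposition}

We measure performance at a given $p\in\cP$ against the benchmark
\[
\mB(p)=\frac{L^4}N+\sup_{x\in X}\big\{L^4\mr(x)-h^2(p_x,p)\big\},\qquad \frac{L^4}N\le\mB(p)\le L^4\Big(\mR+\frac1N\Big).
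\]
It discounts hard parts of the model that lie far from $p$.

\section{Design of the estimate}\label{sec:design}
\subsection{The plan}\label{sec:plan}
We shall see that every mixture is close to one with about $1+N\mR$ components. A search over all such supports takes exponential time in general, while maximum likelihood over all of $X$ overfits (Section \ref{sec:ill}). We use a convex program that lies between the two.

Let $r\in\cP$ be a current estimate with $r\ge\bar p/N$, and let $S\ge1$ be a budget. Write $P_m$ for the average over a batch of $m$ observations independent of $r$. A {\em stage} solves
\begin{equation}\label{stage}
\max_{x,u}\Big\{\Psi(x,u):=P_m\,\psi(f_{x,u}):\ x\in X,\ u\in\bR^n_+,\ \sum_ju_j\le S\Big\},
\end{equation}
where
\[
f_{x,u}=\sum_j\min\Big[\frac{x_ja_j}{r},\,u_j\Big],\qquad \psi(f)=\frac{f-1}{f+1}.
\]
Since $\psi$ is concave and increasing on $\bR_+$, the function $\Psi$ is jointly concave. Bounded scores of this type come from $\rho$-estimation and robust testing \cite{BBS,Suresh}. The variables $u_j$ relax the indicators of the support, as in perspective reformulations \cite{GuL}. The budget lets about $S$ components contribute freely, but it prevents many more than $S$ components from each fitting its own observation.

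We show that the optimal value of (\ref{stage}) is large when $r$ is far from the truth, and that {\em any} point with a large value reduces the Kullback--Leibler divergence when mixed with $r$.

In Sections \ref{sec:below} and \ref{sec:above} the data have an arbitrary density $p_*$, and $p\in\cP$ is fixed. We set
\begin{gather*}
K=\lceil64L^2\rceil,\quad m=\Big\lfloor\frac N{K+1}\Big\rfloor,\quad \varepsilon=\frac{\mB(p)}{L^4},\\
\beta=h^2(p_*,p),\quad \rho=h(p,r),\quad \err=\beta+\mB(p),
\end{gather*}
and assume that
\begin{equation}\label{standing}
L\ge L_0,\qquad \mB(p)\le1,\qquad 160N\varepsilon\le S\le320N\varepsilon,
\end{equation}
where $L_0$ is a sufficiently large absolute constant. Then $N\varepsilon\ge1$, $S\le N$, $m\ge1$ and $N/m\le CL^2$.

\subsection{Bounding $\Psi$ from below}\label{sec:below}
For $M\succeq0$ and $d\ge0$, let $\tau_d(M)$ be the sum of the eigenvalues of $M$ other than the $\lfloor d\rfloor$ largest. Equivalently, it is the minimum of $\Tr(\Pi M)$ over orthoprojectors $\Pi$ with $\dim\ker\Pi\le d$. Both of our bounds use the following tool, which is in the spirit of iterated rounding \cite{BF}.

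\begin{lemma}\label{lem:elim}
Let $M\succeq0$ be an $s\times s$ matrix, and let $\ell$ homogeneous linear equations in $z\in\bR^s$ be given. If $d+\ell\le s/4$, the equations have a solution with
\[
\max_jz_j=\|z\|_\infty=1,\qquad z^TMz\le8\tau_d(M)/s .
\]
\end{lemma}

Multiplying the weights by $1-z_j$ removes a component at a small cost. Repeating the operation gives a sparse approximation, and with it a good feasible point of (\ref{stage}).

\begin{proposition}\label{prop:below}
(i) There is $q\in\cP$ with at most $16N\varepsilon$ components such that $h^2(q,p)\le16\varepsilon\ln n$.

(ii) With probability at least $1-e^{-5L}$, the optimal value of (\ref{stage}) is at least $\rho^2/16-C\,\err$.
\end{proposition}

\subsection{Bounding $\Psi$ from above}\label{sec:above}
The next bound is the core of the paper.

\begin{proposition}\label{prop:above}
There is an absolute constant $\alpha\in[1/2,1]$ such that, with probability at least $1-e^{-5L}$, every feasible point of (\ref{stage}) satisfies
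\[
\Psi(x,u)\le\alpha\int p\ln\frac{r+p_x}{2r}+\frac{\rho^2}{32}+C\,\err .
\]
\end{proposition}

The proof removes components from $(x,u)$ one at a time, now paying in the {\em empirical} objective. When $s$ components remain, a union bound costs about $sL$. But the budget forces most clipping levels down to $O(S/s)$, so the relevant random quantities are $O(S/s)$, and the two effects cancel. A similar balance across sparsity scales underlies the chaining argument of \cite{RV}. The removal occurs only in the proof.

\subsection{Assembling the estimate}
If $m=0$, put $\wh p=\bar p$. Otherwise form $K+1$ disjoint batches of size $m$ and proceed as follows.
\begin{enumerate}
\item For each $S\in\{1,2,4,\dots\}$ with $S\le N$, start from $r_1=\bar p$. For $t=1,\dots,K$, solve (\ref{stage}) to accuracy $1/N$ with $r=r_t$ and the $t$-th batch. If $(x,u)$ is the solution found, set
\[
r_{t+1}=\Big(1-\frac1N\Big)\frac{r_t+p_x}2+\frac{\bar p}N .
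\]
\item Let $\mathcal Q$ be the set of all iterates $r_t$, for all $S$. Using the last batch, output
\[
\wh p=p_{\wh x}\in\mathop{\rm Argmin}_{q\in\mathcal Q}\ \max_{q'\in\mathcal Q}\ P_m\frac{q'-q}{q'+q}.
\]
\end{enumerate}

\begin{theorem}\label{thm:main}
The estimate $\wh p$ is computed in time polynomial in $n$ and $N$. For every density $p_*$ of the observations and every $p\in\cP$, with probability at least $1-N^{-2}$,
\[
h^2(\wh p,p_*)\le C\big[h^2(p_*,p)+\mB(p)\big].
\]
\end{theorem}

Together with Proposition \ref{prop:lower}, this gives (\ref{intro}) and a local form of it.

\begin{theorem}\label{thm:minimax}
(i) For every dictionary and every $N$,
\[
\mR/1000\le\Risk^*\le\sup_{p\in\cP}\Risk[\wh p\,|\,p]\le CL^4\,\mR .
\]
(ii) For every estimate $\wt p$, efficient or not, and every $p\in\cP$,
\[
\Risk[\wh p\,|\,p]\le C\Big[\frac{L^4}N+\sup_{q\in\cP}\Big\{2000L^4\,\Risk[\wt p\,|\,q]-\tfrac12h^2(p,q)\Big\}\Big].
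\]
\end{theorem}

Part (ii) says that, above the level $L^4/N$, no estimate can be much better than $\wh p$ throughout a neighbourhood of $p$.

\begin{corollary}\label{cor}
(i) {\em Kullback--Leibler loss.} $\sup_{p\in\cP}\bE_p\,\KL(p\|\wh p)$ is at most $CL^5$ times the minimax risk for this loss.

(ii) {\em Continuous mixtures.} When run on a net, $\wh p$ has risk at most $CL^4(\Risk^*_\Theta+1/N)$ at every mixture, where $\Risk^*_\Theta$ is the minimax risk over all mixtures of the family.

(iii) {\em Poisson counts.} A randomized estimate, computable in time polynomial in $n$, $d$ and $\bar\lambda$, has worst-case risk at most $C\ln^4(n\bar\lambda)(\Risk^*_{\rm Poi}+1)$, where $\Risk^*_{\rm Poi}$ is the minimax risk of the Poisson problem.

(iv) {\em Linear images.} For a matrix $B$ and a norm $\|\cdot\|$, let $\Risk^*_B$ be the infimum of the radii within which $Bx$ can be estimated with probability at least $7/8$ for all $x\in X$. For every $x\in X$, with probability at least $1-N^{-2}$, simultaneously for all $B$ and all norms,
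\[
\|B\wh x-Bx\|\le CL^2\sqrt{1+N\mR}\ \Risk^*_B .
\]
\end{corollary}

\paragraph{Remark} By (iv), a single estimate is near-minimax for all $B$ and all norms whenever $N\mR$ is polylogarithmic. We do not claim that the powers of $L$ are sharp.

\section{Two illustrations}\label{sec:ill}
{\em The first illustration} shows that maximum likelihood cannot replace $\wh p$. The mechanism is classical \cite{Bahadur,BM93}. Let $N\ge4$, let $U$ be uniform on $\{1,\dots,N^3\}$, and take
\[
a_0={\rm Ber}(\tfrac14)\otimes U,\qquad a_j={\rm Ber}(\tfrac34)\otimes\big[(1-\tfrac1N)U+\tfrac1N\delta_j\big],\quad 1\le j\le N^3 .
\]
Every mixture is within $2/N$ in $h^2$ of some ${\rm Ber}(\vartheta)\otimes U$ with $\vartheta\in[\frac14,\frac34]$. Hence $\Risk^*\le C/N$, and $\wh p$ has risk $O(\ln^4N/N)$.

A maximum likelihood estimate $q$ satisfies $\sum_ia_j(\omega_i)/q(\omega_i)\le N$ for all $j$, with equality if $a_j$ has positive weight. Taking for $j$ the second coordinate of $\omega_i$ gives $q(\omega_i)\ge1/(4N^2)$. Then $\sum_ia_0(\omega_i)/q(\omega_i)\le3<N$, so $a_0$ has weight zero. Comparing first marginals, $h^2(q,a_0)\ge2-\sqrt3$ for {\em every} sample, including samples drawn from $a_0$.

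{\em The second illustration} shows that the accuracy attained by $\wh p$ cannot be computed in advance. This is in contrast with the Gaussian case \cite{Zhang}.

\begin{proposition}\label{prop:np}
For every $c\in(0,1/2)$ it is NP-hard to approximate $\Risk^*$ within a factor $n^{1/2-c}$, given a rational stochastic matrix $A$ and a sample size $N$ polynomial in $n$.
\end{proposition}

The reason is that one component can hide the information carried by another. Finding the hardest signal then amounts to finding a large independent set in a graph.

\appendix
\section{Proofs}
\subsection{Elementary facts}
For nonnegative integrable $q,r$ put $D(q,r)=\int(q-r)^2/(q+r)$. We use freely that $h$ is a metric, that $h^2$ is jointly convex, and that $h^2\le D\le2h^2$ and $h^2(q,r)\le\int|q-r|$. For $\phi=(q-r)/(q+r)$,
\begin{equation}\label{ident}
\int q\phi=\tfrac12\int(q-r)+\tfrac12D,\qquad\int r\phi=\tfrac12\int(q-r)-\tfrac12D,\qquad\int(q+r)\phi^2=D .
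\end{equation}
For densities we have $h^2\le\KL$. If $p\le Rr$ with $R\ge1$, we also have the standard reverse bound (cf.\ \cite{BM98})
\begin{equation}\label{klh}
\KL(p\|r)\le(2+\ln R)\,h^2(p,r),
\end{equation}
which follows from $y\ln y-y+1\le(2+\ln R)(\sqrt y-1)^2$ on $[0,R]$.

Let $|\phi|\le1$ and let $p,q$ be densities. The identity $p-q=(\sqrt p-\sqrt q)^2+2\sqrt q(\sqrt p-\sqrt q)$ gives
\begin{equation}\label{change}
\Big|\int(p-q)\phi\Big|\le\vartheta\int q\phi^2+(1+1/\vartheta)\,h^2(p,q)\qquad\hbox{for all }\vartheta>0 .
\end{equation}
Applied to $\phi^2$, this yields $\int p_*\phi^2\le2\int q\phi^2+2h^2(p_*,q)$. Bernstein's inequality and (\ref{change}) therefore imply that, for fixed $\phi$ and $q$, with probability at least $1-2e^{-y}$,
\begin{equation}\label{conc}
\Big|P_m\phi-\int q\phi\Big|\le\frac18\int q\phi^2+C\Big[\frac ym+h^2(p_*,q)\Big].
\end{equation}

Finally, in the setting of Section \ref{sec:plan} put
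\[
k(x)=N\varepsilon+NL^{-4}h^2(p_x,p).
\]
By the definition of $\mB(p)$ we have $k(x)\ge1+N\mr(x)$. At most $N\mr(x)$ eigenvalues of $F(x)$ are $\ge1/N$, and the others sum to at most $\mr(x)$. Projecting out the eigenvectors of the former, together with $x$, gives
\begin{equation}\label{tail}
\tau_{k(x)}(G(x))\le k(x)/N .
\end{equation}

\subsection{Proof of Proposition \ref{prop:lower}}
Write $p=p_x$ and $F=F(x)$. For $z\in[-\frac14,\frac14]^n$ let $q_z=p+\sum_jz_jx_j(a_j-p)$. This is the mixture with weights $x_j(1+z_j-x^Tz)\in[x_j/2,3x_j/2]$. Hence $q_z\in\cP$ and $p/2\le q_z\le3p/2$. Moreover, $\int(q_z-q_{z'})^2/p=(z-z')^TF(z-z')$, and the Fisher information of $N$ observations about $z$ is $\preceq2NF$.

Give $z$ the density
\[
e^{-V(z)}\propto\exp\{-Nz^TFz/2\}\prod_j\cos^2(2\pi z_j),\qquad\nabla^2V=NF+8\pi^2\,{\rm Diag}\{\cos^{-2}(2\pi z_j)\}.
\]
It is even and $\nabla^2V\succeq NF+I$, so the Brascamp--Lieb inequality \cite{BL} gives $\bE zz^T\preceq(NF+I)^{-1}$. Therefore
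\[
\bE\,h^2(q_z,p)\le\bE\,z^TFz\le\Tr\big(F(NF+I)^{-1}\big)\le\mr(x).
\]

The marginal density of $z_j$ is $w(y)\cos^2(2\pi y)$, where $w$ is even and, by Pr\'ekopa's theorem, log-concave. Both factors are nonincreasing in $|y|$. Chebyshev's integral inequality thus gives $\bE\cos^{-2}(2\pi z_j)=\int w\le2\int w\cos^2(2\pi y)=2$. The prior density and its gradient vanish on the boundary of the cube. So the information matrix of the prior equals $\bE\nabla^2V\preceq NF+16\pi^2I$. By the matrix van Trees inequality (see, e.g., \cite{GL}), every bounded estimate $\wh z$ satisfies
\[
\bE(\wh z-z)(\wh z-z)^T\succeq(3NF+16\pi^2I)^{-1}.
\]

Given $\wt p$, clip it pointwise to $[p/2,3p/2]$ and call the result $\bar q$. Then
\[
h^2(\wt p,q_z)\ge h^2(\bar q,q_z)\ge\tfrac16\int(\bar q-q_z)^2/p .
\]
Project $\bar q$, in $L_2(1/p)$, onto the affine space $\{q_z:z\in\bR^n\}$. This gives $q_{\wh z}$ with $\wh z$ bounded (take $\wh z$ in the range of $F$), and $h^2(\wt p,q_z)\ge\frac16(\wh z-z)^TF(\wh z-z)$. Hence the Bayes risk is at least
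\[
\frac16\sum_i\frac{\lambda_i(F)}{3N\lambda_i(F)+16\pi^2}\ge\frac{\mr(x)}{1000}.\eqno\square
\]

\subsection{Proof of Lemma \ref{lem:elim}}
Intersect the solution space with the range of a projector that attains $\tau_d(M)$, and let $\Pi$ be the orthoprojector onto the intersection. Then $\Tr(\Pi M\Pi)\le\tau_d(M)$ and $\sum_j(1-\Pi_{jj})\le s/4$. So at least $s/2$ indices have $\Pi_{jj}\ge1/2$, and one of them also has $(\Pi M\Pi)_{jj}\le2\tau_d(M)/s$. Take $z=\Pi e_j/\Pi_{jj}$. Then $z_j=1$ and $\|z\|_2^2=1/\Pi_{jj}\le2$, whence $\|z\|_\infty=1$. Finally, $z^TMz\le4(\Pi M\Pi)_{jj}$. \hfill$\square$

\medskip
We shall apply the lemma to matrices that vanish outside the support of $x$, and we take $z_j=0$ there. Deleting zero rows and columns does not change $\tau_d$.

\subsection{Proof of Proposition \ref{prop:below}}
(i) Start from $x$ with $p_x=p$. Suppose that the current $x$ has $s>16N\varepsilon$ nonzero entries and that $\KL(p_x\|p)\le16\varepsilon\ln n$. Then $k(x)\le2N\varepsilon$, so $k(x)+2\le s/4$. Put $w=\sum_jz_jx_ja_j$, and apply Lemma \ref{lem:elim} to $G(x)$ with the two equations
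\[
z^Tx=0,\qquad\int w\ln(p_x/p)=0 .
\]
By (\ref{tail}), $z^TG(x)z\le16\varepsilon/s$. The vector $x'_j=(1-z_j)x_j$ belongs to $X$ and has smaller support. We have $p_{x'}=(1-y)p_x$ with $y=w/p_x\in[-1,1]$. Since $(1-y)\ln(1-y)\le-y+y^2$, the two equations give
\[
\KL(p_{x'}\|p)\le\KL(p_x\|p)+\int w^2/p_x\le\KL(p_x\|p)+16\varepsilon/s .
\]
The successive values of $s$ are distinct integers in $[2,n]$, so the divergence never exceeds $16\varepsilon\ln n$. We can therefore continue until $s\le16N\varepsilon$.

(ii) Let $q=p_x$ be as in (i). Put $u_j=10$ on the support of $x$ and $u_j=0$ elsewhere. This point is feasible by (\ref{standing}), and $f_{x,u}\ge\min[q/r,10]$. Let $\phi=\psi(\min[q/r,10])$ and $D=D(q,r)$.

The functions $\phi$ and $\psi(q/r)$ differ only on $\{q>10r\}$. There the difference is at most $2/11$, and $q\le\frac{110}{81}(q-r)^2/(q+r)$. By (\ref{ident}),
\[
\int q\phi\ge\Big(\frac12-\frac{20}{81}\Big)D\ge\frac D4,\qquad\int q\phi^2\le D .
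\]
Now (\ref{conc}) with $y=6L$ gives
\[
\Psi(x,u)\ge P_m\phi\ge D/8-C\big[L/m+h^2(p_*,q)\big].
\]
It remains to note that $D\ge\rho^2/2-h^2(q,p)$, and that each of $L/m$, $h^2(q,p)$, $h^2(p_*,q)$ is at most $C\,\err$. \hfill$\square$

\subsection{Proof of Proposition \ref{prop:above}}
Setting $u_j=0$ whenever $x_j=0$ does not change $f_{x,u}$. Call a feasible pair $v=(x,u)$ with this property a {\em state}, and call the number of nonzero entries of $x$ its {\em size}. To a state we attach
\[
g_j=\min[x_ja_j/r,u_j],\quad f=\sum_jg_j,\quad\gamma=\frac g{1+f},\quad M(v)=P_m\,\gamma\gamma^T,\quad W=\int(p_x-rf).
\]
Here $g=(g_1,\dots,g_n)^T$, and $W=1-\int rf\ge0$ is the mass lost by clipping.

\paragraph{Step 1: two uniform bounds.} We claim that, with probability at least $1-e^{-5L}$, for every $s$ and every state $v$ of size $s$,
\begin{equation}\label{unifa}
\Psi(v)\le\int p\Big[\psi(f)+\frac18\psi(f)^2\Big]+C\Big[\frac{sL}m+\beta\Big],
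\end{equation}
and, if $s\ge48(k(x)+S)$,
\begin{equation}\label{unifb}
\tau_{s/8}(M(v))\le C\Big[\frac{k(x)}N+\frac{SL}m+\sqrt{S/s}\,\big(\rho^2+W+\beta\big)\Big].
\end{equation}

For each $s$, fix a net $\mathcal V_s$ of states of size $s$ such that every state of size $s$ is within $\ell_1$-distance $(nN)^{-2}$ of the net. Choosing a support and then a grid cell, we can ensure $\ln|\mathcal V_s|\le CsL$. Since $a_j/r\le nN$, passing from $v$ to a nearest net point $\wt v=(\wt x,\wt u)$ changes $g$ by at most $1/N$ in $\ell_1$-norm, at every point of the sample space. Hence each of $\psi(f)$, $\psi(f)^2$, $W$ and $\|\Pi\gamma\|_2^2$, for any orthoprojector $\Pi$, changes by at most $C/N$. Also $k(\wt x)\le3k(x)$, by the triangle inequality for $h$.

For a point $(x,u)\in\mathcal V_s$ put $\bar u=16S/s$. Let $\Pi$ be the orthoprojector whose kernel is spanned by the $e_j$ with $u_j>\bar u$ and by the kernel of a projector attaining $\tau_{k(x)}(G(x))$. It does not depend on the batch. Using (\ref{tail}), we get
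\begin{equation}\label{piprop}
\dim\ker\Pi\le\frac s{16}+k(x),\qquad\Tr(\Pi G(x))\le\frac{k(x)}N,\qquad\|\Pi\gamma\|_2^2\le\frac{\bar uf}{(1+f)^2}\le\bar u .
\end{equation}
Apply (\ref{conc}), with $q=p$ and $y$ a large multiple of $sL$, to the functions $\psi(f)$ and $\|\Pi\gamma\|_2^2/\bar u$ of all points of all the nets. By the union bound, all these inequalities hold with probability at least $1-e^{-5L}$. Those for $\psi(f)$ imply (\ref{unifa}). The others give
\begin{equation}\label{emp}
P_m\|\Pi\gamma\|_2^2\le\frac98\int p\,\|\Pi\gamma\|_2^2+C\Big[\frac{SL}m+\bar u\beta\Big].
\end{equation}

We bound the integral in (\ref{emp}) when $\theta:=\sqrt{\bar u}\le1$. Let $b=(x_ja_j/r)_j$ and $\eta=\|b-g\|_1=p_x/r-f$, so that $\int r\eta=W$. Split the sample space into three regions.
\begin{itemize}
\item On $\{p>4r\}$ we have $p\le4(\sqrt p-\sqrt r)^2$. By (\ref{piprop}), this region contributes at most $4\bar u\rho^2$.
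\item On $\{p\le4r,\ \eta>\theta\}$ we have $p\le4r\eta/\theta$. This region contributes at most $4\bar uW/\theta=4\theta W$.
\item On $\{p\le4r,\ \eta\le\theta\}$ we have $(1+f)^2\ge\eta+f=p_x/r$ and $\|\Pi g\|_2^2\le2\|\Pi b\|_2^2+2\theta\eta$. This region contributes at most
\[
8\int\frac{r^2\|\Pi b\|_2^2}{p_x}+8\theta W=8\,\Tr(\Pi G(x))+8\theta W .
\]
\end{itemize}
Hence $\int p\|\Pi\gamma\|_2^2\le8k(x)/N+12\theta(\rho^2+W)$ at every net point with $\bar u\le1$.

Now let $v$ be any state of size $s\ge48(k(x)+S)$, and let $\Pi$ be the projector of its net point $\wt v$. Then $\bar u\le1$ and $\dim\ker\Pi\le s/16+3k(x)\le s/8$. Therefore $\tau_{s/8}(M(v))\le P_m\|\Pi\gamma\|_2^2$. Passing to $\wt v$ and using (\ref{emp}) gives (\ref{unifb}).

The rest of the proof is deterministic and takes place on this event.

\paragraph{Step 2: removing components.} Let $\kappa\ge48$ be a constant, to be fixed below. Suppose that the current state has size $s>\kappa(k(x)+S)$. Put $w=\sum_jz_jx_ja_j$ and $\zeta=z^Tg$. Apply Lemma \ref{lem:elim} to $M(v)$, with $d=s/8$ and the six equations
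\[
z^Tx=0,\quad z^Tu=0,\quad\int r\zeta=0,\quad\int\frac{pw}{r+p_x}=0,\quad\int w\sqrt{p/p_x}=0,\quad P_m\frac\zeta{(1+f)^2}=0 .
\]
The integrals are finite because $|w|\le p_x$ and $|\zeta|\le f$. Multiply $x_j$ and $u_j$ by $1-z_j$. This replaces $p_x$ by $p_x-w$ and, by homogeneity, $f$ by $f-\zeta$. The equations have the following effects.
\begin{itemize}
\item By the first two, we get a state, and its size is smaller.
\item By the third, $W$ is unchanged.
\item By the fourth and the concavity of the logarithm, $\int p\ln\frac{r+p_x}{2r}$ does not increase.
\item By the fifth and the concavity of the square root, $\int\sqrt{pp_x}$ does not increase. So $k(x)$ does not decrease.
\item By the sixth, $\Psi$ decreases by at most $2z^TM(v)z\le16\tau_{s/8}(M(v))/s$. Indeed, $f-\zeta\ge0$ and
\[
\psi(f-\zeta)=\psi(f)-\frac{2\zeta}{(1+f)^2}-\frac{2\zeta^2}{(1+f)^2(1+f-\zeta)} .
\]
\end{itemize}

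Start from an arbitrary state $v$ and repeat. The process ends at a state $v'=(x',u')$ of size at most $\kappa(k(x')+S)$. Write $f'=f_{x',u'}$ and $H=h^2(p_{x'},p)$. The sizes at which steps were made are distinct integers in $(\kappa S,n]$. Over these sizes, $\sum1/s\le L$ and $\sum\sqrt S\,s^{-3/2}\le C/\sqrt\kappa$. Summing (\ref{unifb}) and using that $k$ does not decrease, we obtain
\[
\Psi(v)\le\Psi(v')+CL\Big[\frac{k(x')}N+\frac{SL}m\Big]+\frac C{\sqrt\kappa}\big(\rho^2+W+\beta\big).
\]
Apply (\ref{unifa}) to $v'$, and substitute $k(x')=N\varepsilon+NL^{-4}H$, $S\le320N\varepsilon$ and $N/m\le CL^2$. This gives
\[
\Psi(v)\le\int p\Big[\psi(f')+\frac18\psi(f')^2\Big]+C\kappa\,\err+\frac{C\kappa}LH+\frac C{\sqrt\kappa}(\rho^2+W),
\]
with $C$ independent of $\kappa$. Let $\delta=1/(84\cdot32)$. Fix $\kappa$ so that $C/\sqrt\kappa\le\delta$, and then take $L_0$ so large that $C\kappa/L_0\le\delta$. We arrive at
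\begin{equation}\label{almost}
\Psi(v)\le\int p\Big[\psi(f')+\frac18\psi(f')^2\Big]+\delta\,(H+W+\rho^2)+C\,\err .
\end{equation}

\paragraph{Step 3: absorbing $H$ and $W$.} Let $q=rf'$ and $D=D(q,r)$. Then $q\le p_{x'}$ and $\int q=1-W$. By (\ref{ident}), $\int r\psi(f')=-(W+D)/2$ and $\int r\psi(f')^2\le D$. So (\ref{change}) with $\vartheta=1/4$ gives
\[
\int p\,\psi(f')\le-\tfrac14(W+D)+5\rho^2 .
\]
The triangle inequality along $p_{x'},q,r,p$ gives $H\le3(W+D+\rho^2)$. Therefore
\[
H+W+\rho^2\le4(W+D+\rho^2)\le84\rho^2-16\int p\,\psi(f').
\]
Insert this in (\ref{almost}) and put $\alpha=1-16\delta\ge1/2$. We get
\[
\Psi(v)\le\alpha\int p\Big[\psi(f')+\frac14\psi(f')^2\Big]+\frac{\rho^2}{32}+C\,\err .
\]
Since $y+y^2/4\le-\ln(1-y)$ on $[-1,1)$, the expression in brackets is at most
\[
-\ln(1-\psi(f'))=\ln\frac{1+f'}2\le\ln\frac{r+p_{x'}}{2r}.
\]
By Step 2, the integral of the last function against $p$ is at most its value at the initial state. \hfill$\square$

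\subsection{Proof of Theorem \ref{thm:main}}
All iterates belong to $\cP$ and satisfy $r_t\ge\bar p/N$. So (\ref{stage}) maximizes a concave function, with Lipschitz constant at most $2nN$ in the $\ell_1$-norm, over a product of two simplices of diameter at most $2N$. The projected subgradient method reaches accuracy $1/N$ in polynomially many operations. There are $O(L^3)$ such programs and $O(L^3)$ candidates in $\mathcal Q$.

If $L<L_0$ or $\mB(p)>1$, then $\mB(p)$ exceeds a positive absolute constant, and the bound follows from $h^2\le2$. Otherwise one of the budgets satisfies (\ref{standing}), and we consider the corresponding run. Each $r_t$ is independent of the $t$-th batch. Hence, with probability at least $1-2Ke^{-5L}$, Propositions \ref{prop:below} and \ref{prop:above} hold at all $K$ stages.

Let $\rho_t=h(p,r_t)$. On this event the solution $x$ found at stage $t$ satisfies
\[
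\int p\ln\frac{r_t+p_x}{2r_t}\ge\frac{\rho_t^2}{32}-C\,\err .
\]
Since $-\ln(1-1/N)\le2/N\le\err$, it follows that
\[
\KL(p\|r_{t+1})\le\KL(p\|r_t)-\rho_t^2/32+C_1\,\err
\]
with an absolute constant $C_1$. Suppose that $\rho_t^2>64C_1\err$ for all $t\le K$. Because $p\le nNr_t$, (\ref{klh}) gives $\rho_t^2\ge\KL(p\|r_t)/L$. So each stage multiplies the divergence by at most $1-1/(64L)$. As $\KL(p\|r_1)\le\ln n$, we get $\rho_{K+1}^2\le e^{-L}\ln n\le1/N$. In either case, some $q^*\in\mathcal Q$ satisfies $h^2(q^*,p_*)\le C\,\err$.

The set $\mathcal Q$ and the choice of $q^*$ are independent of the last batch. Put $T(q',q)=P_m[(q'-q)/(q'+q)]$. By (\ref{ident}), (\ref{conc}) and the union bound, with probability at least $1-e^{-5L}$,
\[
T(q^*,q)\ge\tfrac38D(q^*,q)-C\,\err\qquad\hbox{for all }q\in\mathcal Q .
\]
Since $T$ is antisymmetric, $\max_qT(q,q^*)\le C\,\err$. By the definition of $\wh p$,
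\[
\tfrac38D(q^*,\wh p)-C\,\err\le T(q^*,\wh p)\le\max_qT(q,q^*)\le C\,\err .
\]
Thus $h^2(\wh p,p_*)\le C\,\err$. The total probability of failure is at most $(2K+1)e^{-5L}\le N^{-2}$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:minimax}}
Theorem \ref{thm:main} with $p_*=p$ gives $\Risk[\wh p\,|\,p]\le C\mB(p)$.

(i) The lower bound is Proposition \ref{prop:lower}. If $N\mR\ge1$, then $\mB(p)\le2L^4\mR$ and we are done. If $N\mR<1$, all eigenvalues of every $F(x)$ are less than $1/N$, so $\Tr F(x)\le\mR$. At $x=(e_i+e_j)/2$ we have $\Tr F(x)=D(a_i,a_j)/4$. Hence $h^2(a_i,a_j)\le4\mR$ for all $i,j$. By convexity, $h^2\le4\mR$ on $\cP\times\cP$, and $\wh p\in\cP$.

(ii) Fix $x$. The average of $2000L^4\Risk[\wt p\,|\,q]-\frac12h^2(p,q)$ under the prior of Proposition \ref{prop:lower} is at least
\[
2L^4\mr(x)-\mr(x)-h^2(p_x,p)\ge L^4\mr(x)-h^2(p_x,p).
\]
So the supremum in (ii) dominates the supremum in the definition of $\mB(p)$. \hfill$\square$

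\subsection{Proof of Corollary \ref{cor}}
(i) We have $\wh p\ge\bar p/N$, so (\ref{klh}) gives $\KL(p\|\wh p)\le Lh^2(p,\wh p)$. The minimax Kullback--Leibler risk is at least $\Risk^*$.

(ii) By convexity, every mixture is within $1/N$ in $h^2$ of $\cP$. Also $\mR\le1000\,\Risk^*\le1000\,\Risk^*_\Theta$, since $\cP$ is a submodel. Apply Theorem \ref{thm:main}.

(iii) Let $N=\lceil\bar\lambda^3\rceil$. To an intensity $\lambda$ associate the distribution $p^\lambda=(1-\|\lambda\|_1/N,\ \lambda/N)$ on $\{0,\dots,d\}$. These distributions form a model (\ref{model}) with $n$ components, and
\[
0\le Nh^2(p^\lambda,p^{\lambda'})-h^2(\lambda,\lambda')\le1 .
\]
The counts of the symbols $1,\dots,d$ in $N$ draws from $p^\lambda$ are within $\bar\lambda^2/N\le1/\bar\lambda$ of the Poisson counts in total variation. This is Le Cam's bound for the total count; given the total, the two laws coincide. An estimate with values in the model has loss at most $2\bar\lambda$, so its risks in the two experiments differ by at most $2$.

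Turn the Poisson counts into a sample by padding with the symbol $0$ and shuffling, and apply $\wh p$. If the total count exceeds $N$, output any point of the model. The risk is at most $CL^4N\Risk^*+2$. Conversely, any Poisson estimate can be projected onto the model, at the cost of a factor $4$, and applied to the counts of a sample. Hence $N\Risk^*\le4\Risk^*_{\rm Poi}+3$.

(iv) We use the two-point argument of \cite{DL}. With probability at least $1-N^{-2}$ we have $h^2(p_{\wh x},p_x)\le\xi^2:=CL^4(\mR+1/N)$, where we may take $C\ge1$. Put $\vartheta=1/(2\xi\sqrt N)\le1$ and $x^\pm=\frac12(\wh x+x)\pm\frac\vartheta2(\wh x-x)\in X$. Then
\[
h^2(p_{x^+},p_{x^-})\le D(p_{x^+},p_{x^-})=\vartheta^2D(p_{\wh x},p_x)\le\frac1{2N}.
\]
The laws of $N$ draws under $x^+$ and $x^-$ are thus within $1/\sqrt2<3/4$ in total variation. No test between them has both errors at most $1/8$. Therefore $\vartheta\|B(\wh x-x)\|\le2\Risk^*_B$. \hfill$\square$

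\subsection{Proof of Proposition \ref{prop:np}}
Take a graph on $\nu\ge2$ vertices with independence number $\iota$. Put $\eta=1/(2\nu^3)$, $N=\nu^2/\eta$ and $n=\nu^2$. The sample space consists of the pairs $(v,i)$, where $v$ is a vertex and $1\le i\le\nu$, and one extra point. The component $a_{v,i}$ has mass $\eta$ at $(v,i)$, mass $1/(2\nu^2)$ at each $(v',i')$ with $v'$ adjacent to $v$, and its remaining mass at the extra point. We claim that
\begin{equation}\label{sandwich}
\iota\nu-1\le N\mR\le(\iota+2)\nu .
\end{equation}

For the lower bound, let $x$ be uniform on the pairs $(v,i)$ with $v$ in a largest independent set. Each such pair, viewed as a sample point, receives mass from its own component only. It contributes $\eta x_{v,i}e_{v,i}e_{v,i}^T$ to $G(x)$, and $\eta x_{v,i}\ge1/N$. So $G(x)$ has at least $\iota\nu$ eigenvalues $\ge1/N$, and $F(x)$ has at least $\iota\nu-1$.

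For the upper bound, take any $x$ and put $y_v=\sum_ix_{v,i}$. The vertices whose $y_v$ strictly exceeds that of every neighbour form an independent set $I$. For $v\notin I$ we have $p_x(v,i)\ge y_v/(2\nu^2)$. Let $\Pi$ project out the $\nu$ restrictions of $x$ to the blocks $\{v\}\times\{1,\dots,\nu\}$, and the vectors $e_{v,i}$ with $v\in I$. Then $\dim\ker\Pi\le(\iota+1)\nu$. At a sample point $(v,i)$, the vector $(x_ja_j)_j$ equals $\eta x_{v,i}e_{v,i}$ plus a combination of the block restrictions. At the extra point it is such a combination. Hence
\[
\Tr(\Pi F(x))\le\Tr(\Pi G(x))\le\sum_{v\notin I}\sum_i\frac{\eta^2x_{v,i}^2}{p_x(v,i)}\le2\nu^2\eta^2=\frac\nu N .
\]
Since $\mr(x)\le\dim\ker\Pi/N+\Tr(\Pi F(x))$, this proves (\ref{sandwich}).

By (\ref{sandwich}) and Theorem \ref{thm:minimax}, the value $\Risk^*$ determines $\iota$ within a factor $C\ln^4\nu$. For every $c>0$, approximating $\iota$ within $\nu^{1-c}$ is NP-hard \cite{Zuckerman}. As $n^{1/2-c}=\nu^{1-2c}$, the claim follows. \hfill$\square$

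\end{document}
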